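\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{mathptmx}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}_+}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dr}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tF}{\widetilde{F}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Av}{Av}
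\DeclareMathOperator{\Err}{Err}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Hamilton--Jacobi conjecture for sparse community detection, with arbitrarily dependent labels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\sigma$ be a random vector of $N$ labels, and suppose that we are shown a sparse random graph whose link probabilities depend on these labels. How much does the graph reveal about~$\sigma$ when $N$ is large? For two communities with independent labels, Dominguez and Mourrat conjectured that the answer is given by the viscosity solution of a Hamilton--Jacobi equation on a space of measures. The proof of the corresponding statement for Gaussian channels uses a concavity property, which Kireeva and Mourrat showed to fail for sparse graphs. We prove the conjecture. Our result covers any number of communities and any positive interaction on graphs or hypergraphs. It also allows for arbitrary dependence between the labels: the only hypothesis is that the free energy converges at the initial time, when the labels are observed one by one. In place of concavity, we use a Jensen inequality that holds along families of increasingly informative observations. We deduce a variational formula for dependent signals, and identify the limit mutual information when the labels form a stationary ergodic field.
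\end{abstract}

\section{Introduction}

Let $\Sigma$ be a finite set. For each integer $N \ge 1$, let $\sigma$ be a random element of $\Sigma^N$, which plays the role of the signal, and let $U$ be a random variable representing side information. We write $P_N(\cdot \mid U)$ for the conditional law of $\sigma$. It need not be a product measure, nor have any symmetry. Fix an integer $k \ge 2$ and a finite family $\cW$ of functions from $\Sigma^k$ to $(0,\infty)$. A \emph{hyperedge} is a tuple $e = (W,i_1,\ldots,i_k) \in \cW \times \{1,\ldots,N\}^k$, and we set $W_e(\tau) := W(\tau_{i_1},\ldots,\tau_{i_k})$ for $\tau \in \Sigma^N$. Given $t \ge 0$, we observe the counts
\begin{equation}
\label{e.counts}
A_e \sim \Poi\big(t \gamma_N W_e(\sigma)\big), \qquad \gamma_N := \frac{1}{k |\cW| N^{k-1}}.
\end{equation}
When $k = 2$, $t = 1$ and $\cW$ consists of one symmetric function $W$, this is the Poisson version of the sparse stochastic block model, in which $i$ and $j$ are linked with probability $W(\sigma_i,\sigma_j)/N$.

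We also consider observations that involve a single site. Let $\Omega$ be the simplex of probability vectors on $\Sigma$. We identify $\Sigma$ with the set of vertices of $\Omega$, and extend each $W \in \cW$ multilinearly to~$\Omega^k$. Let $\cX \subset (0,\infty)^\Sigma$ be a compact set containing every function
\begin{equation}
\label{e.field}
h : a \mapsto W(m_1,\ldots,m_{j-1},a,m_{j+1},\ldots,m_k), \qquad W \in \cW, \quad 1 \le j \le k, \quad m_\ell \in \Omega,
\end{equation}
and let $\cM$ be the set of finite nonnegative measures on $\cX$. Given $\mu \in \cM$, we observe at each site~$i$ a Poisson point process $\Pi_i$ on $\cX$ with intensity $h(\sigma_i) \, \d\mu(h)$. All the $A_e$ and $\Pi_i$ are independent conditionally on $(\sigma,U)$. The likelihood of a configuration $\tau \in \Sigma^N$ is proportional to
\begin{equation}
\label{e.likelihood}
L(\tau) := \prod_e \Big( W_e(\tau)^{A_e} \exp\big(-t\gamma_N W_e(\tau)\big) \Big) \prod_{i=1}^N \Big( \exp\Big(-\int h(\tau_i) \, \d\mu(h)\Big) \prod_{h \in \Pi_i} h(\tau_i) \Big),
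\end{equation}
and the \emph{free energy} is the random variable
\begin{equation*}
F_N(t,\mu) := \frac 1N \log \sum_{\tau \in \Sigma^N} P_N(\tau \mid U) L(\tau).
\end{equation*}
It determines the mutual information between the signal and the observations, through
\begin{equation}
\label{e.mi}
I(\sigma;(A,\Pi) \mid U) = \E \log L(\sigma) - N \, \E F_N(t,\mu),
\end{equation}
where the first term on the right side is explicit.

At $t = 0$ there is no graph, and the signal is seen through a memoryless channel. We assume that this simpler problem has a limit:
\begin{equation}
\tag{A}
\label{e.A}
\text{for every finitely supported $\mu \in \cM$, \ $F_N(0,\mu)$ tends in probability to a constant $\psi(\mu)$.}
\end{equation}
For independent and identically distributed labels without side information, this is the law of large numbers. Set $g(z) := z \log z - z$. For $\nu$ in the set $\Pr(\Omega)$ of probability measures on $\Omega$, and for $h \in \cX$, define
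\begin{equation*}
G_\nu(h) := \int g(h \cdot m) \, \d\nu(m), \qquad \sC(\nu) := \frac{1}{k|\cW|} \sum_{W \in \cW} \int g\big(W(m_1,\ldots,m_k)\big) \, \d\nu^{\otimes k}.
\end{equation*}
The number $\sC(\nu)$ depends only on the function $G_\nu$, by \eqref{e.C.monotone} below, so we may write $\sH(G_\nu) := \sC(\nu)$. Denoting by $D_\mu f$ the density of the Gateaux derivative of $f$ in $\mu$, consider the Hamilton--Jacobi equation
\begin{equation}
\label{e.hj}
\dr_t f = \sH(D_\mu f) \quad \text{on } (0,\infty) \times \cM, \qquad f(0,\cdot) = \psi.
\end{equation}
This paper is about the following problem.
\begin{equation}
\tag{Q1}
\label{e.Q1}
\text{Does $F_N$ converge to the viscosity solution of \eqref{e.hj}?}
\end{equation}
We show in Theorem~\ref{t.main} that the answer is positive under the sole assumption \eqref{e.A}. This assumption is necessary, being part of the conclusion at $t = 0$.

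For two communities with independent labels, a positive answer was conjectured by Dominguez and Mourrat \cite[Conjecture~1]{DM}. They constructed the viscosity solution in \cite{DMpde}. In \cite{DM}, they proved that it bounds the limit superior of the mean free energy from above, and obtained equality for disassortative models, where $\sH$ is convex. In \cite{DMcrit}, they showed that the limit, if it exists, is the value carried by some characteristic line of the equation.

The mutual information of the sparse block model with independent labels has also been studied by other methods, following the predictions of \cite{DKMZ}. Under convexity assumptions on the interaction, the existence of the limit was shown in \cite{AM}, and its value was found in \cite{CKPZ}. The assortative model with two balanced communities was solved in \cite{YP}, building on \cite{ACGP}, by showing that a belief-propagation recursion has a unique nontrivial fixed point. For more communities, this approach succeeds in some ranges of parameters and fails in others \cite{GP}. These works make essential use of the independence of the labels.

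For dense models with Gaussian noise, the analogue of Question~\ref{e.Q1} was settled in \cite{CMX}. The signal there may have dependent coordinates, provided that the free energy concentrates and that the initial condition is continuously differentiable. The proof rests on the joint convexity of the free energy in its parameters. Convexity of all or part of the initial condition also underlies the recent identifications of viscosity solutions for spin glasses and perceptrons in \cite{CIM, CM}. Kireeva and Mourrat \cite{KM} discovered that this route is closed for sparse graphs: already for two communities, the function $\psi$ is not convex. In the assortative case, $\sH$ is not convex either.

It was also observed in \cite{KM} that the entries of the Hessian nevertheless all have the expected sign. Our proof starts from a stronger form of this monotonicity. The derivative $D_\mu \E F_N(t,\mu)$ equals $G_{\nu}$, where $\nu = \nu_N(t,\mu)$ is the law of the posterior marginal at a random site, and this law increases with $(t,\mu)$ for the convex order. We show that $\sC$ satisfies Jensen's inequality when such an increasing family is averaged against a \emph{product} measure on the parameters. Now, one can only hope for $\E F_N$ to satisfy \eqref{e.hj} approximately at most values of the parameters, since there may be phase transitions. Our Jensen inequality turns this weak information into a pointwise one: the average of $\E F_N$ over a small cube is an approximate supersolution everywhere. This gives the bound that was missing in \cite{DM}. The argument does not look at the local structure of the graph or of the signal, which explains why no independence is needed.

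Section~\ref{s.answer} contains the definition of the viscosity solution and the answer to Question~\ref{e.Q1}. In Section~\ref{s.variational}, we determine which characteristic line carries the solution, and thus obtain a variational formula for every signal satisfying \eqref{e.A}. Section~\ref{s.community}, which can be read directly after Section~\ref{s.answer}, returns to the stochastic block model. There we derive the conjecture of \cite{DM} in its original form, and treat labels that form a stationary ergodic field.

\section{Answer to Question~\ref{e.Q1}}
\label{s.answer}

We first make precise what it means to solve \eqref{e.hj}. Let $\cE(\nu_1,\ldots,\nu_k)$ be the symmetric $k$-linear form on signed measures obtained by symmetrizing
\begin{equation*}
\frac{1}{|\cW|} \sum_{W \in \cW} \int g\big(W(m_1,\ldots,m_k)\big) \, \d\nu_1(m_1) \cdots \d\nu_k(m_k).
\end{equation*}
For $\nu \in \Pr(\Omega)$, let $\hat\nu$ be the law of the function \eqref{e.field} when $W$ and $j$ are uniform and the $m_\ell$ have law $\nu$, all independently. For $\rho,\nu \in \Pr(\Omega)$, we then have
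\begin{equation}
\label{e.E}
k\,\sC(\nu) = \cE(\nu,\ldots,\nu), \qquad \int G_\rho \, \d\hat\nu = \cE(\rho,\nu,\ldots,\nu).
\end{equation}
Differentiating along $\nu_s = (1-s)\nu + s\rho$ gives
\begin{equation}
\label{e.C.monotone}
\sC(\rho) - \sC(\nu) = \int_0^1 \!\! \int (G_\rho - G_\nu) \, \d\hat\nu_s \, \d s \le \sup_{\cX} \, (G_\rho - G_\nu).
\end{equation}

As in \cite{DMpde}, the solution is defined through finite-dimensional equations. An \emph{approximation scheme} is a sequence, indexed by $K$, of finite sets $D_K \subset \cX$, measurable maps $\pi_K : \cX \to D_K$, and Lipschitz functions $\sH_K : \R^{D_K} \to \R$ that are nondecreasing in each coordinate, such that
\begin{equation}
\label{e.scheme}
\eta_K := \sup_{h \in \cX} |\pi_K(h) - h| \to 0, \qquad \ep_K := \sup_{\nu \in \Pr(\Omega)} |\sH_K(G_\nu) - \sC(\nu)| \to 0.
\end{equation}
Inside $\sH_K$, the function $G_\nu$ is restricted to $D_K$. Schemes exist: since the functions $G_\nu$ are uniformly Lipschitz, \eqref{e.C.monotone} shows that $\ep_K = O(\eta_K)$ for
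\begin{equation*}
\sH_K(p) := \inf_{\nu \in \Pr(\Omega)} \Big( \sC(\nu) + \max_{h \in D_K} \big(p_h - G_\nu(h)\big) \Big).
\end{equation*}

We identify a measure on $D_K$ with the vector of its masses, and write $y = (t,\mu)$ for a point of the orthant $\cO_K := \R_+ \times \R_+^{D_K}$. Its coordinate directions other than time are denoted by $\mathbf e_h$, with derivatives $\dr_h$ and gradient $\nabla$. A Lipschitz function $u : \cO_K \to \R$ is an \emph{$\ep$-subsolution} if
\begin{equation*}
\dr_t \phi(y) - \sH_K(\nabla\phi(y)) \le \ep
\end{equation*}
whenever $\phi$ is smooth and $u - \phi$ has a local maximum at an interior point $y$. It is an \emph{$\ep$-supersolution} if the left side is at least $-\ep$ at every interior local minimum of $u-\phi$. As usual, it suffices to consider strict extrema.

We use the following facts, which hold for any nondecreasing Lipschitz nonlinearity and require no boundary condition \cite[Appendix~A]{DMpde}. For every Lipschitz initial condition, there is a unique function $f_K$ with this initial condition that is both a $0$-subsolution and a $0$-supersolution. Moreover, a $0$-subsolution that lies below a $0$-supersolution at $t = 0$ does so on all of $\cO_K$. Applying this to $u \mp \ep t$, we see that if $u(0,\cdot) = f_K(0,\cdot)$, then
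\begin{equation}
\label{e.comparison}
u \le f_K + \ep t \ \text{ if $u$ is an $\ep$-subsolution}, \qquad u \ge f_K - \ep t \ \text{ if $u$ is an $\ep$-supersolution}.
\end{equation}
We take the restriction of $\psi$ as the initial condition for $f_K$, and write $\pi_K\mu$ for the image of $\mu$ under~$\pi_K$. We call $f$ the \emph{viscosity solution} of \eqref{e.hj} if $f_K(t,\pi_K\mu) \to f(t,\mu)$ for every $(t,\mu)$ and every approximation scheme.

\begin{theorem}[Convergence to the viscosity solution]
\label{t.main}
Under Assumption~\eqref{e.A}, the equation \eqref{e.hj} has a viscosity solution $f$, and for every $t \ge 0$ and $\mu \in \cM$,
\begin{equation*}
\lim_{N \to \infty} \E \big| F_N(t,\mu) - f(t,\mu) \big| = 0.
\end{equation*}
The same holds if, in both the assumption and the conclusion, $N$ is restricted to a subsequence.
\end{theorem}

We begin with the substitute for convexity. For $\nu,\nu' \in \Pr(\Omega)$, write $\nu \preceq \nu'$ if $\int \varphi \, \d\nu \le \int \varphi \, \d\nu'$ for every continuous convex $\varphi : \Omega \to \R$. The next lemma is closely related to the concavity criterion for comparing channels in \cite{vD}. For binary symmetric channels, sign rules of this type are used in coding theory \cite{KYMP}.

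\begin{lemma}
\label{l.sign}
If $\nu \preceq \nu'$ and $\rho \preceq \rho'$, then for all $\lambda_3,\ldots,\lambda_k \in \Pr(\Omega)$,
\begin{equation*}
\cE(\nu'-\nu, \, \rho'-\rho, \, \lambda_3,\ldots,\lambda_k) \ge 0.
\end{equation*}
\end{lemma}

\begin{proof}
If all but two arguments of some $W \in \cW$ are frozen in $\Omega$, what remains is a bilinear form $B$ with positive coefficients. It is thus enough to show, for each such $B$, that
\begin{equation*}
\varphi(m) := \int g(B(m,m')) \, \d(\rho'-\rho)(m')
\end{equation*}
is convex on $\Omega$, since then $\int \varphi \, \d(\nu'-\nu) \ge 0$. The second derivative of $\varphi$ in a direction $v$ is
\begin{equation*}
\int \frac{B(v,m')^2}{B(m,m')} \, \d(\rho'-\rho)(m').
\end{equation*}
The integrand is convex in $m'$, because $(x,z) \mapsto x^2/z$ is convex on $\R \times (0,\infty)$. Hence the integral is nonnegative.
\end{proof}

The following statement combines Jensen's inequality for functions with nondecreasing increments, in the spirit of Brunk \cite{Brunk}, with the induction used for Harris's inequality \cite{Harris}.

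\begin{proposition}[Jensen's inequality along increasing families]
\label{p.jensen}
Let $\xi$ be uniform on a cube $[0,r]^d$, and let $\nu : [0,r]^d \to \Pr(\Omega)$ be measurable and nondecreasing for $\preceq$ in each coordinate. Then
\begin{equation*}
\sC\big(\E \, \nu(\xi)\big) \le \E \, \sC\big(\nu(\xi)\big).
\end{equation*}
\end{proposition}

\begin{proof}
Averaging $\nu$ over one coordinate preserves its monotonicity in the others. We can therefore integrate the coordinates one at a time, and assume that $d = 1$. Let $\bar\nu := \E\,\nu(\xi)$, and write $\rho^{[j]}$ for $j$ repetitions of an argument $\rho$. For $2 \le j \le k$, set
\begin{equation*}
\Psi(x,x') := \cE\big(\nu(x)^{[j-1]}, \nu(x'), \bar\nu^{[k-j]}\big).
\end{equation*}
For $x \le x'$ and $\alpha := \nu(x') - \nu(x)$, we have
\begin{multline*}
\Psi(x',x') - \Psi(x',x) - \Psi(x,x') + \Psi(x,x) \\ = \cE\big(\nu(x')^{[j-1]},\alpha,\bar\nu^{[k-j]}\big) - \cE\big(\nu(x)^{[j-1]},\alpha,\bar\nu^{[k-j]}\big).
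\end{multline*}
The right side telescopes into $j-1$ terms. In each of them, two arguments equal $\alpha$ and the others are probability measures, so each is nonnegative by Lemma~\ref{l.sign}. The left side is symmetric in $(x,x')$, and is therefore nonnegative for all $x,x'$. Evaluating it at two independent copies of $\xi$ gives
\begin{equation*}
\E \, \cE\big(\nu(\xi)^{[j]},\bar\nu^{[k-j]}\big) \ge \E \, \cE\big(\nu(\xi)^{[j-1]},\bar\nu^{[k-j+1]}\big).
\end{equation*}
For $j = k$ the left side is $k\,\E\,\sC(\nu(\xi))$, and for $j = 2$ the right side is $k\,\sC(\bar\nu)$.
\end{proof}

We next collect elementary properties of the free energy. Let $\cF_{t,\mu}$ be the $\sigma$-algebra generated by $(U,A,\Pi)$, and let $\la\cdot\ra$ be the average over $\tau$ for the conditional law of $\sigma$ given $\cF_{t,\mu}$. Let $m_i \in \Omega$ be the $i$-th marginal of this law, and define
\begin{equation*}
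Q := \frac 1N \sum_{i=1}^N \delta_{m_i}, \qquad \nu_N(t,\mu) := \E \, Q, \qquad \tF_N(t,\mu) := \E[F_N(t,\mu) \mid \sigma,U].
\end{equation*}
We write $\Av_e$ for the average over all hyperedges, and $\|\mu\|$ for the supremum of $\int \varphi \, \d\mu$ over $1$-Lipschitz functions with $|\varphi| \le 1$. In the next two lemmas, $C$ depends only on $\Sigma$, $k$, $\cW$ and $\cX$. In particular, it does not depend on the law of $(\sigma,U)$.

\begin{lemma}
\label{l.basic}
For every value of $(\sigma,U)$, we have $\tF_N(0,0) = 0$, as well as
\begin{align}
\label{e.lip}
|\tF_N(t,\mu) - \tF_N(t',\mu')| & \le C\big(|t-t'| + \|\mu-\mu'\|\big), \\
\label{e.var}
\Var(F_N(t,\mu) \mid \sigma,U) & \le C \big(t + \mu(\cX)\big)/N.
\end{align}
The mean free energy satisfies
\begin{equation}
\label{e.derivatives}
\dr_t \E F_N = \frac 1k \Av_e \E \, g(\la W_e \ra), \qquad D_\mu \E F_N = G_{\nu_N}.
\end{equation}
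It is convex in $t$, and along each half-line $(\mu + s\delta_h)_{s \ge 0}$. Finally,
\begin{equation}
\label{e.monotone}
t \le t' \ \text{ and } \ \mu \le \mu' \quad \Longrightarrow \quad \nu_N(t,\mu) \preceq \nu_N(t',\mu').
\end{equation}
\end{lemma}

\begin{proof}
Increasing $A_e$ by one adds $\log\la W_e\ra$ to $NF_N$, and inserting a point $h$ into $\Pi_i$ adds $\log(h\cdot m_i)$. These quantities are bounded, and the total intensity is at most $CN(t+\mu(\cX))$. The Poincar\'e inequality for Poisson processes \cite[Chapter~18]{LP} bounds the variance by the integral of the mean squared increments against the intensity, which gives \eqref{e.var}. Differentiating both the intensities \cite[Chapter~19]{LP} and the exponential factors in \eqref{e.likelihood}, we find
\begin{align*}
\dr_t \tF_N & = \frac 1k \Av_e \E\big[ W_e(\sigma) \log\la W_e\ra - \la W_e\ra \mid \sigma,U \big], \\
D_\mu \tF_N(h) & = \frac 1N \sum_{i=1}^N \E\big[ h(\sigma_i) \log(h\cdot m_i) - h\cdot m_i \mid \sigma,U \big].
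\end{align*}
Both expressions are bounded and the second is Lipschitz in $h$, whence \eqref{e.lip}. Given $\cF_{t,\mu}$, the conditional means of $W_e(\sigma)$ and $h(\sigma_i)$ are $\la W_e\ra$ and $h\cdot m_i$, so taking expectations yields \eqref{e.derivatives}.

For $t \le t'$ and $\mu \le \mu'$, we realize the observations at $(t',\mu')$ by superposing those at $(t,\mu)$ and conditionally independent ones with parameters $(t'-t,\mu'-\mu)$. The likelihoods multiply, so the posterior given both families is the posterior given their superposition. Hence the posterior at $(t,\mu)$ is the conditional expectation, given $\cF_{t,\mu}$, of the posterior at $(t',\mu')$. Jensen's inequality gives \eqref{e.monotone}. Since $g$ is convex, it also shows that the derivatives in \eqref{e.derivatives} are nondecreasing.
\end{proof}

To relate the time derivative to $\sC$, we use the pinning argument of \cite{Montanari, CKPZ}. Given an integer $M \ge 1$, let $\theta$ be uniform on $\{0,\ldots,M-1\}$ and let $j_1,j_2,\ldots$ be uniform sites, all independent of each other and of the rest. The \emph{pinned model} is obtained by adding $\theta$ and $(j_\ell,\sigma_{j_\ell})_{\ell \le \theta}$ to the side information.

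\begin{lemma}
\label{l.pinning}
Pinning changes $F_N(t,\mu)$ by at most $CM/N$ in $L^1$, even conditionally on the choice of pinned sites. In the pinned model, if $i_1,\ldots,i_p$ are independent uniform sites, then the expected total variation distance between the posterior law of $(\sigma_{i_1},\ldots,\sigma_{i_p})$ and $m_{i_1}\otimes\cdots\otimes m_{i_p}$ is at most $Cp/\sqrt M$. In particular, in this model,
\begin{equation}
\label{e.time}
|\dr_t \E F_N - \E\,\sC(Q)| \le C/\sqrt M.
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be the set of configurations that agree with $\sigma$ at the pinned sites. Pinning adds $\log\la\one_B\ra - \log P_N(B \mid U)$ to $NF_N$, where the bracket is that of the original model. The mean absolute value of each logarithm is a conditional entropy of at most $M$ labels, which proves the first claim.

Let $s_\ell \in [0,\log|\Sigma|]$ be the conditional entropy of $\sigma_{j_{\ell+1}}$ given the original observations, the sequence of sites $(j_1,j_2,\ldots)$, and $\sigma_{j_1},\ldots,\sigma_{j_\ell}$. On the event $\theta = \ell$, we may take $i_q = j_{\ell+q}$. The expected relative entropy of the joint posterior law with respect to the product of its marginals is then $\sum_{q=0}^{p-1}(s_\ell - s_{\ell+q})$. By telescoping, its average over $\ell < M$ is at most $p^2\log|\Sigma|/M$, and Pinsker's inequality gives the second claim. The estimate \eqref{e.time} follows from the case $p = k$ and \eqref{e.derivatives}, since $\sC(Q) = k^{-1}\Av_e g(W(m_{i_1},\ldots,m_{i_k}))$.
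\end{proof}

The heart of the proof is the next proposition. We fix an approximation scheme and an index~$K$.

\begin{proposition}[Deterministic limits solve the equation]
\label{p.limits}
Consider any sequence of laws for $(\sigma,U)$, with $N \to \infty$ along a subsequence. Suppose that $\E|F_N(y) - u(y)| \to 0$ locally uniformly in $y \in \cO_K$, for some deterministic function $u$. Then $u$ is a $3\ep_K$-subsolution and a $3\ep_K$-supersolution.
\end{proposition}

\begin{proof}
The function $u$ is Lipschitz by \eqref{e.lip}. We pass to the pinned model with $M = \lceil\sqrt N\rceil$, which preserves the hypothesis by Lemma~\ref{l.pinning}, and we set $u_N := \E F_N$. In this proof, constants may depend on $K$. There are three steps.

\smallskip
\noindent\emph{Step 1.} We first derive an approximate equation for $u_N$. For $\delta > 0$, let
\begin{equation*}
\Err_{N,\delta}(y) := \sum_{h \in D_K} \Big( \frac{u_N(y+\delta\mathbf e_h) - u_N(y)}{\delta} - \dr_h u_N(y) \Big).
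\end{equation*}
We claim that
\begin{equation}
\label{e.approx}
\big|\dr_t u_N(y) - \sC(\nu_N(y))\big| \le 2\ep_K + C \Err_{N,\delta}(y) + o(1),
\end{equation}
where $o(1)$ tends to zero as $N \to \infty$ with $\delta$ fixed, locally uniformly in $y$.

Fix $h \in D_K$, couple the observations at $y$ and $y+\delta\mathbf e_h$ by superposition, and set
\begin{equation*}
X := G_Q(h), \qquad Y := \delta^{-1} \, \E\big[F_N(y+\delta\mathbf e_h) - F_N(y) \mid \cF_y\big],
\end{equation*}
where $Q$ is computed at $y$. Conditionally on $\cF_y$, the increment of $F_N$ is the free energy, at the point $\delta\mathbf e_h$, of the model whose prior is the posterior at $y$. By Lemma~\ref{l.basic} applied to that model, $\delta Y$ is a convex function of $\delta$ that vanishes at zero and has slope $X$ there. Hence $X \le Y$, and so
\begin{equation*}
\E|X - \E X| \le \E|X-Y| + \E|Y - \E Y| + |\E Y - \E X| = 2(\E Y - \E X) + \E|Y - \E Y|.
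\end{equation*}
The difference $\E Y - \E X$ is the term indexed by $h$ in $\Err_{N,\delta}(y)$. The last term is $o(1)$, because $Y$ converges in $L^1$ to a constant. On the other hand, $\E X = G_{\nu_N}(h)$, and \eqref{e.scheme} gives
\begin{equation*}
|\sC(Q) - \sC(\nu_N)| \le 2\ep_K + C \sum_{h \in D_K} |G_Q(h) - G_{\nu_N}(h)|.
\end{equation*}
Taking expectations and using \eqref{e.time}, we obtain \eqref{e.approx}.

\smallskip
\noindent\emph{Step 2.} We prove the subsolution property, by a contact-point argument as in \cite{DM}. Suppose that $u - \phi$ has a strict local maximum at an interior point $y$. There are points $y_N \to y$ that maximize $u_N - \phi$ over a fixed ball centered at $y$. For large $N$, the first derivatives of $u_N$ and $\phi$ agree at $y_N$. For $\delta$ smaller than half the radius of the ball, we also have
\begin{equation*}
u_N(y_N+\delta\mathbf e_h) - u_N(y_N) \le \phi(y_N+\delta\mathbf e_h) - \phi(y_N) \le \delta\,\dr_h u_N(y_N) + C_\phi\delta^2.
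\end{equation*}
Thus $\Err_{N,\delta}(y_N) \le |D_K| C_\phi\delta$. Since $\nabla u_N$ is the restriction of $G_{\nu_N}$ to $D_K$, the estimates \eqref{e.approx} and \eqref{e.scheme} give
\begin{equation*}
\dr_t\phi(y_N) - \sH_K(\nabla\phi(y_N)) \le 3\ep_K + C C_\phi\delta + o(1).
\end{equation*}
We let $N \to \infty$ and then $\delta \to 0$.

\smallskip
\noindent\emph{Step 3.} We prove the supersolution property. Let $\xi$ be uniform on the cube $[0,r]\times[0,r]^{D_K}$, write $\E_\xi$ for the average over $\xi$, and set
\begin{equation*}
v_N(y) := \E_\xi \, u_N(y+\xi), \qquad v(y) := \E_\xi \, u(y+\xi), \qquad \bar\nu_N(y) := \E_\xi \, \nu_N(y+\xi).
\end{equation*}
Each partial derivative of $v$ is $1/r$ times the difference between the averages of $u$ on two opposite faces of a cube, and likewise for $v_N$. It follows that $v$ is continuously differentiable, and that the first derivatives of $v_N$ converge to those of $v$.

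The term indexed by $h$ in $\Err_{N,\delta}$ is the average over $s \in [0,\delta]$ of $\dr_h u_N(\cdot+s\mathbf e_h) - \dr_h u_N$. The function $\dr_h u_N$ is bounded, and the laws of $\xi$ and $\xi+s\mathbf e_h$ are within $s/r$ in total variation. Therefore $\E_\xi \Err_{N,\delta}(y+\xi) \le C\delta/r$, and \eqref{e.approx} gives
\begin{equation*}
\dr_t v_N(y) \ge \E_\xi \, \sC(\nu_N(y+\xi)) - 2\ep_K - C\delta/r - o(1).
\end{equation*}
By \eqref{e.monotone}, Proposition~\ref{p.jensen} applies to $\nu_N(y+\cdot)$. Since $\nu \mapsto G_\nu$ is linear, $\nabla v_N$ is the restriction of $G_{\bar\nu_N}$ to $D_K$. Hence
\begin{equation*}
\E_\xi \, \sC(\nu_N(y+\xi)) \ge \sC(\bar\nu_N(y)) \ge \sH_K(\nabla v_N(y)) - \ep_K.
\end{equation*}
Letting $N \to \infty$ and then $\delta \to 0$, we conclude that
\begin{equation}
\label{e.classical}
\dr_t v - \sH_K(\nabla v) \ge -3\ep_K \quad \text{at every point of } \cO_K.
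\end{equation}
As $r \to 0$, the function $v$ converges uniformly to $u$. If $u-\phi$ has a strict interior local minimum at~$y$, then $v-\phi$ has local minima at points converging to $y$. At these points, \eqref{e.classical} holds with $\phi$ in place of $v$, and we pass to the limit.
\end{proof}

For a dependent signal, we do not know in advance that $F_N(t,\mu)$ concentrates when $t > 0$. We get around this by conditioning the signal on the approximate value of the function $\tF_N$.

\begin{proof}[Proof of Theorem~\ref{t.main}]
By \eqref{e.lip} and \eqref{e.var}, the convergence in \eqref{e.A} holds in $L^1$, and $\psi$ is Lipschitz. Thus $f_K$ is well defined. By \eqref{e.lip}, the restriction of $\tF_N$ to $\cO_K$ takes values in a fixed set of functions that is compact for locally uniform convergence. Let $\operatorname{dist}$ be a metric for this topology. Consider a subsequence along which $\tF_N$ converges in law, and let $u$ be any point in the support of the limit law. By \eqref{e.A}, we have $u(0,\cdot) = \psi$. We claim that
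\begin{equation}
\label{e.claim}
|u(t,\mu) - f_K(t,\mu)| \le 3\ep_K t \qquad \text{on } \cO_K.
\end{equation}

Every neighborhood of $u$ has positive probability under the limit law. We can therefore find $N_j \to \infty$ such that, for $N = N_j$, the event $\operatorname{dist}(\tF_N,u) < 1/j$ has probability at least $1/N$. Since $\tF_N$ is a function of $(\sigma,U)$, there are a value $z$ of $U$ and a set $B \subset \Sigma^N$ such that
\begin{equation*}
P_N(B \mid z) \ge 1/N, \qquad \operatorname{dist}(\tF_N,u) < 1/j \ \text{ whenever $U = z$ and $\sigma \in B$}.
\end{equation*}
Fix $U = z$. Let $\E^B$ and $F_N^B$ be the expectation and the free energy of the model whose prior is $P_N(\cdot \mid z)$ conditioned on $B$. The law of the observations given $\sigma$ is unchanged, so \eqref{e.var} shows that $\E^B|F_N(y) - u(y)| \to 0$ locally uniformly. The random variable
\begin{equation*}
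R := \exp\big(N(F_N^B(y) - F_N(y))\big) = \frac{\la\one_B\ra}{P_N(B \mid z)} \le N
\end{equation*}
is the density of the law of the observations in the conditioned model with respect to their law given $U = z$. In particular $\E^B[1/R] = 1$. Since $|\log R| \le \log N + 1/R$, we get
\begin{equation*}
\E^B|F_N^B(y) - F_N(y)| \le \frac{1+\log N}{N}.
\end{equation*}
The conditioned models thus satisfy the hypothesis of Proposition~\ref{p.limits}, with limit $u$. The claim \eqref{e.claim} now follows from \eqref{e.comparison}.

As the subsequence and the point $u$ were arbitrary, \eqref{e.claim} and \eqref{e.var} give
\begin{equation*}
\limsup_{N\to\infty} \E|F_N(y) - f_K(y)| \le 3\ep_K t \qquad \text{for every } y = (t,\mu) \in \cO_K.
\end{equation*}
For general $\mu \in \cM$, we have $\|\mu - \pi_K\mu\| \le \eta_K\mu(\cX)$. Using \eqref{e.lip} and \eqref{e.var} once more,
\begin{equation*}
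\limsup_{N\to\infty} \E|F_N(t,\mu) - f_K(t,\pi_K\mu)| \le 3\ep_K t + C\eta_K\mu(\cX),
\end{equation*}
with $C$ independent of $K$. The right side tends to zero as $K \to \infty$. Hence $f_K(t,\pi_K\mu)$ is a Cauchy sequence, and $F_N(t,\mu)$ converges in $L^1$ to its limit. In particular, this limit is the same for all approximation schemes.
\end{proof}

\section{A variational formula for dependent signals}
\label{s.variational}

The characteristic lines of \eqref{e.hj} can be described in terms of the problem without a graph. As $\psi$ need not be differentiable, we work with its approximations. Let
\begin{equation*}
\psi_n(\mu) := \E F_n(0,\mu), \qquad \Gamma_n(\mu) := \nu_n(0,\mu),
\end{equation*}
so that $D_\mu\psi_n(\mu) = G_{\Gamma_n(\mu)}$. Both maps are continuous for weak convergence, since the laws of the Poisson processes $\Pi_i$ are. For the initial condition $\psi_n$, a characteristic line through $(t,\mu)$ corresponds to a measure $\nu$ with $\nu = \Gamma_n(\mu+t\hat\nu)$, and it carries the value
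\begin{equation*}
\cP_n(t,\mu;\nu) := \psi_n(\mu+t\hat\nu) - (k-1)\,t\,\sC(\nu).
\end{equation*}
This is the Bethe functional of the cavity method \cite{DKMZ, CKPZ}, with the usual one-site problem replaced by the memoryless observation of the entire signal. Several lines may pass through the same point, which leads to a question raised in \cite{DMcrit} for independent labels.
\begin{equation}
\tag{Q2}
\label{e.Q2}
\text{Which characteristic line gives the limit free energy?}
\end{equation}
We show that it is the one with the largest value. Define
\begin{equation*}
\cB_n(t,\mu) := \max\big\{ \cP_n(t,\mu;\nu) \ : \ \nu \in \Pr(\Omega), \ \nu = \Gamma_n(\mu+t\hat\nu) \big\}.
\end{equation*}
The constraint cannot be dropped in general \cite{DMcrit}.

\begin{theorem}[Selection of the characteristic]
\label{t.variational}
Under Assumption~\eqref{e.A}, for every $t \ge 0$,
\begin{equation*}
f(t,0) = \lim_{n\to\infty} \cB_n(t,0).
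\end{equation*}
\end{theorem}

We need the following lemma, which adapts an argument on potential functions from \cite{KYMP}. It shows in particular that $\cB_n$ is well defined.

\begin{lemma}
\label{l.iteration}
Fix $n$ and $(t,\mu)$, and write $T\nu := \Gamma_n(\mu+t\hat\nu)$. The set of fixed points of $T$ is nonempty and compact. If $\nu \preceq T\nu$ or $T\nu \preceq \nu$, then $\cP_n(t,\mu;\nu) \le \cB_n(t,\mu)$.
\end{lemma}

\begin{proof}
We first check that $T$ preserves the order. If $\nu \preceq \nu'$, then Strassen's theorem \cite{Strassen} provides a pair $(m,m')$ with marginals $\nu,\nu'$ and $\E[m' \mid m] = m$. Inserting independent copies of this pair into \eqref{e.field}, we obtain a pair $(h,h')$ with marginals $\hat\nu,\hat\nu'$ and $\E[h' \mid h] = h$. Let $\kappa$ be its law. At each site~$i$, consider a Poisson process of pairs with intensity $t\,h'(\sigma_i)\,\d\kappa(h,h')$. The second coordinates form the observation with parameter $t\hat\nu'$, and the likelihood depends only on them. The first coordinates form the observation with parameter $t\hat\nu$. As in the proof of \eqref{e.monotone}, we conclude that $T\nu \preceq T\nu'$.

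Suppose that $\nu \preceq T\nu$, and let $\nu_s := (1-s)\nu + sT\nu$. Then $\nu \preceq \nu_s \preceq T\nu \preceq T\nu_s$. By \eqref{e.E} and Lemma~\ref{l.sign},
\begin{equation*}
\frac{\d}{\d s}\cP_n(t,\mu;\nu_s) = (k-1)\,t\,\cE(T\nu_s - \nu_s, \, T\nu - \nu, \, \nu_s,\ldots,\nu_s) \ge 0.
\end{equation*}
If $T\nu \preceq \nu$, both differences change sign and the inequality is the same. In either case, the sequence $(T^j\nu)_{j \ge 0}$ is monotone and $\cP_n$ is nondecreasing along it. The sequence converges, because differences of convex functions are dense in $C(\Omega)$, and its limit is a fixed point by continuity. This proves the inequality. All values of $T$ have the same barycenter $m_*$, so $\delta_{m_*} \preceq T\delta_{m_*}$ and a fixed point exists. Compactness follows from the continuity of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.variational}]
For $N$ a multiple of $n$, the \emph{$n$-block model} is the model in which the signal and the side information consist of $N/n$ independent copies of the pair $(\sigma,U)$ of size $n$. Its free energy at $(0,\mu)$ is an average of independent copies of $F_n(0,\mu)$. By Theorem~\ref{t.main}, its free energy therefore converges to the solution $f^{(n)}$ of \eqref{e.hj} with initial condition $\psi_n$. We show in four steps that $f^{(n)}(t,0) \to f(t,0)$ and that $f^{(n)}(t,0) = \cB_n(t,0)$.

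\smallskip
\noindent\emph{Step 1.} We prove that $f^{(n)}(t,0) \to f(t,0)$. Choose an increasing sequence $(N_n)$ such that the $n$-block model with $N_n$ sites has mean free energy within $1/n$ of $f^{(n)}(t,0)$ at the point $(t,0)$. Since $F_n(0,\mu) \to \psi(\mu)$ in $L^1$, this sequence of models satisfies \eqref{e.A} with the same function $\psi$. Theorem~\ref{t.main}, applied along $(N_n)$, gives the claim. From now on, $n$ is fixed, and constants may depend on $n$ and $t$.

\smallskip
\noindent\emph{Step 2.} We prove that $\cB_n(t,0) \le f^{(n)}(t,0)$. Let $y = (t,\mu) \in \cO_K$, and let $\nu$ attain the maximum in $\cB_n(y)$. If $y' = (t',\mu')$ differs from $y$ in one coordinate only, then $\Gamma_n(\mu'+t'\hat\nu)$ is comparable to $\Gamma_n(\mu+t\hat\nu) = \nu$, by \eqref{e.monotone}. Lemma~\ref{l.iteration} yields
\begin{equation}
\label{e.touch}
\cB_n(y') \ge \cP_n(y';\nu), \qquad \text{with equality at } y' = y.
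\end{equation}
The functions $\cP_n(\cdot\,;\nu)$ are Lipschitz uniformly in $\nu$, so \eqref{e.touch} implies that $\cB_n$ is Lipschitz on $\cO_K$. Suppose that $\cB_n - \phi$ has an interior local maximum at $y$. By \eqref{e.touch}, so does $\cP_n(\cdot\,;\nu) - \phi$ along each coordinate line through $y$. Therefore
\begin{equation*}
\dr_h\phi(y) = G_\nu(h), \qquad \dr_t\phi(y) = \int G_\nu\,\d\hat\nu - (k-1)\sC(\nu) = \sC(\nu).
\end{equation*}
Thus $\cB_n$ is an $\ep_K$-subsolution with initial condition $\psi_n$. We apply \eqref{e.comparison} and let $K \to \infty$.

\smallskip
\noindent\emph{Step 3.} For the converse bound, we compute the effect of adding one block, following the cavity method of \cite{ASS, CKPZ, DMcrit}. We use the pinned $n$-block model with $\mu = 0$ and a fixed parameter $M$, and write $b_N(s) := N\,\E F_N(s,0)$. In this step and the next, $o(1)$ denotes a quantity that vanishes as $N \to \infty$ and then $M \to \infty$.

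Fix $t > 0$, and let $t_N := t\,(N/(N+n))^{k-1}$, so that $t_N\gamma_N = t\gamma_{N+n}$. We compare the \emph{small} system, with $N$ sites and time $t_N$, to the \emph{large} system, with $N+n$ sites and time $t$. The symbols $\la\cdot\ra$, $m_i$, $Q$ refer to the small system, and $m_i^+$, $Q^+$ to the large one. We claim that, for all continuous $\varphi : \Omega \to \R$ and $\Phi : \Pr(\Omega) \to \R$,
\begin{gather}
\label{e.cavity.1}
b_{N+n}(t) - b_N(t_N) = n\,\E\,\psi_n(t\hat Q) + o(1), \\
\label{e.cavity.2}
\frac 1N \sum_{i \le N} \E|m_i^+ - m_i| = o(1), \\
\label{e.cavity.3}
\E\Big[\Phi(Q)\,\frac 1n \sum_{v=1}^n \varphi(m^+_{N+v})\Big] = \E\Big[\Phi(Q)\int\varphi\,\d\Gamma_n(t\hat Q)\Big] + o(1).
\end{gather}

The laws of the pinned sites in the two systems are within $O(M/N)$ in total variation. We may therefore use the pins of the small system in both. By Lemma~\ref{l.pinning}, this changes $b_{N+n}(t)$ by $O(M^2/N)$. The large system then has two additional pieces of data: the side information $U'$ of the new block, and the counts of the hyperedges that meet this block. Let $J$ be the sum of these counts, and let $\Lambda(\tau,\zeta)$ be the product of the corresponding factors in \eqref{e.likelihood}, for $\tau \in \Sigma^N$ and $\zeta \in \Sigma^n$. We have $|\log\Lambda| \le C(1+J)$, and the ratio of the two partition functions is
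\begin{equation*}
R := \sum_{\zeta} P_n(\zeta \mid U')\,\la\Lambda(\tau,\zeta)\ra.
\end{equation*}
Let $\PP^0$ be the law under which the new counts are independent $\Poi(t\gamma_{N+n})$ variables, independent of all other data. Under $\PP^0$, the variable $J$ is Poisson with mean $\lambda_N = nt + O(1/N)$. The true law of the data has density $\exp(\lambda_N)R$ with respect to $\PP^0$.

We now approximate $\Lambda$ under $\PP^0$. Hyperedges with at least two indices in the new block have total rate $O(1/N)$ and can be discarded. Each new site $N+v$ then belongs to a $\Poi(t_N)$ number of hyperedges. For each of them, the function $W$, the position of the new site, and the other $k-1$ sites are uniform and independent. Inserting the marginals $m_i$ of these other sites into \eqref{e.field}, we obtain a point process $\Pi'_v$ on $\cX$. Given the data of the small system, the $\Pi'_v$ are independent Poisson processes with intensity $t_N\hat Q$.

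The exponential part of $\Lambda$ is $\exp(-t_N\sum_v \bar h_{\bar\tau}(\zeta_v))$. Here $\bar\tau \in \Omega$ is the empirical distribution of $\tau$, and $\bar h_m$ is the average over $W$ and $j$ of the function \eqref{e.field} with all $m_\ell$ equal to $m$. By Lemma~\ref{l.pinning} with $p = 2$, we have $\E\la|\bar\tau - \bar m|^2\ra = o(1)$, where $\bar m$ is the barycenter of $Q$. By multilinearity, $\bar h_{\bar m} = \int h\,\d\hat Q(h)$. Let $i \le N$ be one more independent uniform site. For each fixed value of $J$, we apply Lemma~\ref{l.pinning} with $p = (k-1)J+1$. This shows that, for all $a \in \Sigma$ and $\zeta \in \Sigma^n$,
\begin{equation}
\label{e.factorization}
\la\Lambda(\tau,\zeta)\one_{\{\tau_i = a\}}\ra - \Lambda^*(\zeta)\,m_i(a) = o(1) \quad \text{in $\PP^0$-probability},
\end{equation}
where
\begin{equation*}
\Lambda^*(\zeta) := \prod_{v=1}^n \Big( \exp\Big(-t_N\int h(\zeta_v)\,\d\hat Q(h)\Big) \prod_{h \in \Pi'_v} h(\zeta_v) \Big).
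\end{equation*}
This is the likelihood \eqref{e.likelihood} of the model with $n$ sites and parameters $(0,t_N\hat Q)$. Moreover, if $R^* := \sum_\zeta P_n(\zeta \mid U')\Lambda^*(\zeta)$, then reweighting $\PP^0$ by $\exp(nt_N)R^*$ gives $(U',\Pi')$ exactly the law of the data in that model, conditionally on the data of the small system.

By \eqref{e.factorization}, we may replace $R$ by $R^*$, the posterior of the new block by $P_n(\zeta \mid U')\Lambda^*(\zeta)/R^*$, and $m_i^+$ by $m_i$, with errors that vanish in $\PP^0$-probability. Both $R$ and $R^*$ lie between $\exp(\pm C(1+J))$, and the exponential moments of $J$ are bounded. These replacements are therefore also valid in expectation. Applying them to $R\log R$, to $R\,|m_i^+ - m_i|$ and to $R\,\Phi(Q)\varphi(m^+_{N+v})$, and using $t_N \to t$, we obtain \eqref{e.cavity.1}, \eqref{e.cavity.2} and \eqref{e.cavity.3}.

\smallskip
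\noindent\emph{Step 4.} We prove that $f^{(n)}(t,0) \le \cB_n(t,0)$. Both sides are continuous in $t$, so we may assume that $t > 0$ is a point of differentiability of the convex function $f^{(n)}(\cdot,0)$. The convex functions $b_N/N$ converge to it, so their derivatives on $[t_N,t]$ converge uniformly to $\dr_t f^{(n)}(t,0)$. Since $N(t-t_N) \to n(k-1)t$, we get from \eqref{e.time} that
\begin{equation*}
b_N(t) - b_N(t_N) = n(k-1)\,t\,\E\,\sC(Q) + o(1).
\end{equation*}
Together with \eqref{e.cavity.1}, this gives
\begin{equation}
\label{e.increment}
b_{N+n}(t) - b_N(t) = n\,\E\,\cP_n(t,0;Q) + o(1).
\end{equation}
By \eqref{e.cavity.2}, the measures $Q$ and $Q^+$ are asymptotically equal. The blocks of the large system, with its own pins, are exchangeable. Hence the left side of \eqref{e.cavity.3} equals $\E[\Phi(Q^+)\int\varphi\,\d Q^+] + o(1)$, and
\begin{equation}
\label{e.fixed}
\E\Big[\Phi(Q)\int\varphi\,\d\big(Q - \Gamma_n(t\hat Q)\big)\Big] = o(1).
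\end{equation}
For each $M$, the limit superior in $N$ of the left side of \eqref{e.increment} is at least $nf^{(n)}(t,0)$. Choose a subsequence attaining it along which $Q$ converges in law, and then a subsequence $M \to \infty$ along which these limits converge in law, say to $Q_\infty$. We obtain
\begin{equation*}
f^{(n)}(t,0) \le \E\,\cP_n(t,0;Q_\infty).
\end{equation*}
Taking $\Phi(\nu) = \int\varphi\,\d(\nu - \Gamma_n(t\hat\nu))$ in \eqref{e.fixed}, with $\varphi$ ranging over a countable dense set, shows that $Q_\infty = \Gamma_n(t\hat Q_\infty)$ almost surely. The last expectation is thus at most $\cB_n(t,0)$.
\end{proof}

\section{Consequences for the stochastic block model}
\label{s.community}

We now take $k = 2$ and $\cW = \{W\}$, with $W$ symmetric. Let $\mathbf G_N$ be the graph in which, given $(\sigma,U)$, each pair $\{i,j\}$ is linked independently with probability $W(\sigma_i,\sigma_j)/N$. Writing $\bar\sigma$ for the empirical distribution of the labels, we have
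\begin{equation}
\label{e.graph}
\frac 1N I(\sigma;\mathbf G_N \mid U) = \frac 12 \sum_{a,b \in \Sigma} \E[\bar\sigma(a)\bar\sigma(b)]\,g(W(a,b)) - \E F_N(1,0) + O\Big(\frac{\log N}{N}\Big).
\end{equation}
Indeed, with $A$ in place of $\mathbf G_N$, this is \eqref{e.mi} and there is no error term. The counts $A_{ij} + A_{ji}$ and $A_{ii}$ form a sufficient statistic for $A$. Given $\sigma$, they can be coupled with the entries of the adjacency matrix so that the differences have mean absolute value $O(N^{-2})$ off the diagonal and $O(N^{-1})$ on it. These integer-valued differences have total entropy $O(\log N)$, which bounds the change in mutual information.

Consider first the setting of \cite{DM}. There is no side information, the labels are independent and identically distributed in $\Sigma = \{-1,1\}$, and $W(a,b) = c + \Delta ab$ with $0 < |\Delta| < c$. The set $\cX$ consists of the functions $h_x(a) = c + \Delta ax$ with $x \in [-1,1]$, so that both $\cX$ and $\Omega$ are identified with $[-1,1]$. The observations in \cite{DM} are Bernoulli trials. A $\Poi(t\binom N2)$ number of trials are made on uniform pairs $(i,j) \in \{1,\ldots,N\}^2$, with weight $w = W(\sigma_i,\sigma_j)$. At each site $i$, further trials are indexed by a Poisson process of points $x$ with intensity $N\mu$, and have weight $w = h_x(\sigma_i)$. A trial succeeds with probability $w/N$. It contributes a factor $w$ to the likelihood if it succeeds, and a factor $1 - w/N$ otherwise. We denote the resulting mean free energy by $\overline F_N(t,\mu)$.

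\begin{proposition}[The conjecture of Dominguez and Mourrat]
\label{p.conjecture}
For every $t \ge 0$ and $\mu \in \cM$, the free energy $\overline F_N(t,\mu)$ converges to the viscosity solution $f(t,\mu)$ constructed in \cite{DMpde}. In particular, for either sign of $\Delta$ and any proportions of the two communities,
\begin{equation*}
\lim_{N\to\infty} \frac 1N I(\sigma;\mathbf G_N) = \frac 12\,\E\,g(c+\Delta\sigma_1\sigma_2) - f(1,0).
\end{equation*}
\end{proposition}

\begin{proof}
Assumption~\eqref{e.A} holds by the law of large numbers. In view of Theorem~\ref{t.main} and \eqref{e.graph}, we only need to match our definitions with those of \cite{DM, DMpde}.

The successful trials form our observations with parameters $(t(N-1)/N,\mu)$. Given $\sigma$, the failures form an independent Poisson process. Its intensity is $1 - O(1/N)$ times that of all trials, which has total mass $O(N^2)$. Its relative entropy with respect to the process of all trials is thus $O(1)$, so the failures add $O(1)$ to the mutual information. The identity \eqref{e.mi} holds in both models, and the terms $\E\log L(\sigma)$ differ by $O(1)$, since $\log(1-w/N) = -w/N + O(N^{-2})$. Using also \eqref{e.lip}, we get $\overline F_N(t,\mu) = \E F_N(t,\mu) + O(1/N)$.

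In \cite{DMpde}, the interval $[-1,1]$ is partitioned into dyadic intervals of length $2^{-K}$, and $\pi_K$ maps each of them to its left endpoint. A constant $b$ is chosen so that $g(c+\Delta xx') + b > 0$ on $[-1,1]^2$. The nonlinearity $\widetilde\sH_K$ built in \cite[Section~2]{DMpde}, written in our coordinates, is nondecreasing, and is Lipschitz for the supremum norm uniformly in $K$. When its cutoff parameter is large enough, it satisfies $\widetilde\sH_K(G_\nu+b) = \sC(\nu) + b/2$ for every probability measure $\nu$ on $D_K$. The solution is defined by solving the equation for $\widetilde\sH_K$ with initial condition $\psi(\mu) + b\mu(\cX)$, subtracting $b\mu(\cX) + bt/2$, and letting $K \to \infty$. This is our construction with $\sH_K(p) := \widetilde\sH_K(p+b) - b/2$. Replacing a general $\nu$ by $\pi_K\nu$ changes $G_\nu$ and $\sC(\nu)$ by $O(2^{-K})$, so \eqref{e.scheme} holds.
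\end{proof}

Theorems~1.1 and~1.2 of \cite{DMcrit}, the second of which describes the asymptotic posterior law of the labels, assume that $\overline F_N$ converges. Proposition~\ref{p.conjecture} removes this assumption.

We next turn to labels with spatial correlations. No mixing condition is imposed, so the labels may for instance be sampled from any ergodic Gibbs measure on the lattice, at any temperature.

\begin{proposition}[Stationary labels]
\label{p.stationary}
Let $(\sigma_x,U_x)_{x \in \Z^d}$ be a stationary ergodic field with values in a finite set. Let $(\sigma,U)$ be its restriction to the cube $\{1,\ldots,\ell\}^d$, and let $N = \ell^d$. Then \eqref{e.A} holds, and with $p_a := \PP[\sigma_0 = a]$,
\begin{equation*}
\lim_{N\to\infty} \frac 1N I(\sigma;\mathbf G_N \mid U) = \frac 12 \sum_{a,b \in \Sigma} p_a p_b\,g(W(a,b)) - f(1,0),
\end{equation*}
where $f$ is the viscosity solution of \eqref{e.hj}.
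\end{proposition}

\begin{proof}
Let $\mu = \sum_h \mu_h\delta_h$ be finitely supported, and let $Y_{x,h}$ be the number of points of $\Pi_x$ at $h$. Denote by $\mathsf p(U,Y)$ and $\mathsf p(U)$ the probabilities of the patterns observed in the cube. Then
\begin{equation*}
F_N(0,\mu) = \frac 1N \log\mathsf p(U,Y) - \frac 1N \log\mathsf p(U) - \frac 1N \sum_{x,h} \log\frac{\mu_h^{Y_{x,h}}}{Y_{x,h}!}.
\end{equation*}
The field $(U_x,Y_x)$ is a factor of the product of an ergodic field and an independent and identically distributed one, so it is ergodic. It takes countably many values and has finite one-site entropy. For such fields, the Shannon--McMillan theorem \cite{Kieffer} states that $-N^{-1}\log\mathsf p$ converges in $L^1$ to the entropy rate. This handles the first two terms, and the ergodic theorem handles the third, so \eqref{e.A} holds. The ergodic theorem also gives $\bar\sigma \to p$, and we conclude with Theorem~\ref{t.main} and \eqref{e.graph}.
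\end{proof}

The variable $U_x$ may record noisy comparisons between $\sigma_x$ and its lattice neighbors. The observed network is then a lattice with random long-range links, which is not locally a tree. Other structured signals have been proposed, such as labels accompanied by high-dimensional covariates \cite{DMMS} or generated by a neural network \cite{DZ}. For these, Theorems~\ref{t.main} and~\ref{t.variational} reduce the computation of the mutual information at bounded degree to a problem in which the graph is absent. We have not carried out this remaining computation, nor verified \eqref{e.A}, for those two models.

\end{document}
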